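\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\len}{length}
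\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tot}{Tot}

\begin{document}
\title[\'Etale cohomology in doubly exponential time]
{Cohomological elimination, covers of affine space, and \'etale cohomology in doubly exponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the compactly supported \'etale cohomology of an arbitrary quasi-projective variety over a finite field, with finite coefficients of order prime to the characteristic, can be computed in doubly exponential expected time. For fixed characteristic and coefficients, and a subvariety of $\bbA^n$ over $\bbF_q$ defined by $s$ polynomials of degree at most $d$, the time is $2^{d^{O(n)}}(s\log q)^{O(1)}$. Both $n$ and $d$ are part of the input, and nothing is assumed about singularities or liftability. The best earlier bound in this generality was primitive recursive. The proof rests on an elimination theorem for local systems on affine space, in which all ranks stay singly exponential, and on a degree bound for the equations of wildly ramified covers. As an application, we bound the complexity of the mod $\ell$ versions of the counting functions in the algebraic Toda theorem of Basu and Patel.
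\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The purpose of this article is to bound the cost of computing \'etale cohomology in positive characteristic. The question is raised by the algebraic Toda theorem of Basu and Patel \cite{BP}. Over any algebraically closed field, they reduce the decision of sentences with a fixed number of blocks of projective quantifiers to the evaluation of one \'etale Poincar\'e polynomial. The varieties produced by this reduction are iterated joins, which are very singular and whose dimension grows with the input. In positive characteristic, no tower of exponentials of fixed height was known to bound the time needed to compute the cohomology of such varieties. We prove a doubly exponential bound for finite coefficients.

\subsection{The complexity of \'etale cohomology}
Let $p\ne\ell$ be primes, let $q$ be a power of $p$, and let $\Lambda=\bbZ/\ell^\nu$.

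\begin{theorem*}[cf.\ Theorem~\ref{thm:main}]
Let $X\subset\bbA^n$ be a locally closed subset defined over $\bbF_q$ by $s$ polynomials of degree at most $d$, where $d\ge2$. A Las Vegas algorithm computes all the groups $\HH^i_c(X_{\overline\bbF_q},\Lambda)$, with the action of Frobenius, in expected time
\[
\ell^{\,(\nu p)^{O(1)}d^{O(n)}}\,(s\log q)^{O(1)}.
\]
For locally closed subsets of a product of projective spaces of total dimension $n$, the same holds with $d^{O(n^2)}$ in place of $d^{O(n)}$.
\end{theorem*}

All implied constants are absolute. The theorem includes the ordinary cohomology of every projective variety and, by duality, of every smooth quasi-projective variety.

In characteristic zero, cohomology can be computed by triangulating the complex points \cite{PTL}, and triangulation takes doubly exponential time \cite{BPR}. In characteristic $p$, computability is a theorem of Madore and Orgogozo \cite{MO}. Their algorithm uses alterations and unbounded searches. Levrat showed that it is primitive recursive \cite[Prop.~4.1.9]{LevT}, and records in \cite{Lev} that this is the only known result on its complexity. Explicit bounds are known for sheaves on curves \cite{Jin,Lev}, and Saxena and Venkatesh \cite{SV} treat point counting on the reductions of a fixed smooth projective surface. Zeta functions can be computed much faster \cite{LW}, but they do not detect torsion, and they do not determine the Betti numbers of a singular variety.

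\subsection{Cohomological elimination}
The usual way to reach the cohomology of an $n$-dimensional variety is through $n$ successive fibrations in curves. At each stage one passes to a cover that trivializes the monodromy. Its degree is exponential in the genus of the fibres, so the genus at the next stage is exponentially larger. This leads to a tower of $n$ exponentials.

We keep the base equal to an affine space and push forward a complex of local systems. Call a complex \emph{$(R,A)$-bounded} if the direct sum of its terms has Euler characteristic at most $RA^j$ in absolute value, after any pullback to $\bbA^j$ by a map of degree at most $3$.

\begin{theorem*}[cf.\ Theorem~\ref{thm:elim}]
Let $K$ be an $(R,A)$-bounded complex of local systems on $\bbA^m$. Make the substitution $(c,t)\mapsto(c+\alpha t^2+\beta t,t)$, where $(\alpha,\beta)$ avoids a certain hypersurface of degree at most $R(A+2)^2$. Then the direct image of $K$ on $\bbA^{m-1}$ is represented by an explicit $(R(A+2),A)$-bounded complex of local systems.
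\end{theorem*}

So all variables can be eliminated with singly exponential ranks, and all monodromy groups that occur have at most doubly exponential order.

That a general quadratic substitution makes direct images locally constant is Achinger's Bertini theorem \cite{Ach}. The resolution we use to represent direct images is a version of Nori's \cite{Nor}. Bounding cohomology through Euler characteristics follows Katz \cite{Kat}. What we add is the bound on the exceptional hypersurface, and an estimate that can be iterated.

\subsection{Equations for covers of affine space}
In characteristic $p$, a small monodromy group does not imply small equations, because of wild ramification. The next result supplies the equations.

\begin{theorem*}[cf.\ Theorem~\ref{thm:gen}]
Let $Z\to\bbA^m$ be a finite \'etale cover whose ramification breaks at infinity are at most $B$ on every line. Then $\cO(Z)$ is generated by functions whose order of growth at infinity is at most $m(B+2)$.
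\end{theorem*}

The proof uses the contraction of degrees by Cartier operators, as in the work of Christol \cite{Chr} and Anderson \cite{And}. We deduce that a family of pointed covers of the line can be recovered from one sufficiently general closed fibre. That fibre is found inside the torsion of a large Jacobian by an algorithm of Couveignes \cite{Cou}. The strategy of locating a small Galois module in a large Jacobian by specialization, and recovering it from a height bound, is due to Couveignes and Edixhoven \cite{EC}.

\subsection{Counting classes and joins}
In Corollary~\ref{cor:count} we deduce doubly exponential bounds over $\overline\bbF_p$ for three problems that arise in \cite{BP}: evaluating the counting functions, deciding cohomological connectivity, and finding the Betti numbers of images.

Our results concern finite coefficients, whereas the counting class of \cite{BP} is defined with $\bbQ_\ell$-coefficients. The $\bbQ_\ell$-Betti numbers of singular varieties in characteristic $p$ are not known to be computable (see \cite[\S11.5]{MO}), and we do not settle this. Nor do we treat the ordinary cohomology of varieties that are neither proper nor smooth.

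Section~\ref{sec:elim} proves the elimination theorem, and Section~\ref{sec:eq} proves the results on covers. The algorithm is given in Section~\ref{sec:alg} and the applications in Section~\ref{sec:app}.

\section{Cohomological elimination for local systems}\label{sec:elim}
Throughout, $k$ is a finite field of characteristic $p$, and cohomology is taken over an algebraic closure. A \emph{local system} is a locally constant constructible sheaf of $\Lambda$-modules. Its \emph{rank} is the length of a stalk. Euler characteristics and Swan conductors are also measured by lengths. We write $(-)^\vee$ for the $\Lambda$-dual.

For a constructible sheaf $\cH$ of generic rank $r$ on $\bbA^1$, the Grothendieck--Ogg--Shafarevich formula reads
\begin{equation}\label{eq:gos}
\chi_c(\bbA^1,\cH)=r-\Sw_\infty\cH-\sum_{x\in\bbA^1}\bigl(r-\len\cH_x+\Sw_x\cH\bigr).
\end{equation}
For a local system this gives $\chi=\chi_c=r-\Sw_\infty$.

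\subsection{Families of lines}
Let $W$ be an affine space, and let $\pi:W\times\bbA^1\to W$ be the projection. We write $t$ for the coordinate on $\bbA^1$, and $\iota_\tau$ for the section $t=\tau$, where $\tau\in k$. Let $\cG$ be a local system on $W\times\bbA^1$. For a geometric point $w$ of $W$, let $\sw(w)$ be the Swan conductor at infinity of $\cG$ on the fibre over $w$. We call $\cG$ \emph{aligned} if $\sw$ is constant.

We need the following form of the Deligne--Laumon theorem \cite{Lau}.

\begin{lemma}\label{lem:swan}
There are a constructible sheaf $\cH$ on $W$, with $\len\cH_w=\sw(w)$, and a distinguished triangle
\begin{equation}\label{eq:tri}
\iota_0^*\cG^\vee(-1)[-2]\longrightarrow R\pi_!\cG^\vee\longrightarrow\cH[-1]\longrightarrow.
\end{equation}
The function $\sw$ never exceeds its generic value. The set $\Sigma$ where it is smaller is empty or a hypersurface, and $\cH$ is locally constant outside $\Sigma$.
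\end{lemma}

\begin{proof}
The first arrow is the Gysin map of the section. On a fibre, $\HH^0_c$ vanishes, and the Gysin map is the surjection of the stalk onto its coinvariants $\HH^2_c$. So the cone is a sheaf $\cH$ placed in degree $1$. Its stalks have length $\sw(w)$ by \eqref{eq:gos}.

Since $\pi$ is affine, $R\pi_!\cG^\vee[\dim W+1]$ lies in perverse degrees $\ge0$. This is \cite[4.1.2]{BBD}, applied to the graded pieces of the $\ell$-adic filtration. By \eqref{eq:tri}, $\cH[\dim W]$ also lies in perverse degrees $\ge0$. Hence $i^!\cH$ lies in ordinary degrees $\ge b$ for every closed immersion $i$ of codimension $\ge b$.

Taking $b=1$ shows that $\cH\to j_*j^*\cH$ is injective for every dense open immersion $j$. Thus every stalk embeds in the generic stalk, and $\cH$ is locally constant exactly where these embeddings are bijective. In particular, $\Sigma$ is closed. Taking $b=2$ shows that $\cH=j_*j^*\cH$ across closed sets of codimension at least two. By purity of the branch locus, $\Sigma$ has no component of codimension at least two.
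\end{proof}

It follows that a direct summand of an aligned local system is aligned. If $\cG$ is aligned, then $R\pi_!\cG^\vee$ has locally constant cohomology sheaves by \eqref{eq:tri}. By Poincar\'e duality, $R\pi_*\cG$ then has locally constant cohomology sheaves and commutes with base change.

\subsection{Eliminating one variable}
For a profinite group $\Phi$ and a finite module $M$, let $\Der(\Phi,M)$ be the module of continuous $1$-cocycles.

\begin{lemma}\label{lem:nori}
For aligned $\cG$ there is an exact sequence of local systems
\[
0\longrightarrow\cG\longrightarrow\cE_\tau(\cG)\longrightarrow\pi^*\cN_\tau(\cG)\longrightarrow0,
\]
functorial in $\cG$ and split along $\iota_\tau$, with the following properties.
\begin{enumerate}
\item Let $\Phi$ be the fundamental group of a geometric fibre, based at $\tau$, and let $M$ be the stalk of $\cG$ there. The corresponding stalk of $\cN_\tau(\cG)$ is $\Der(\Phi,M)$, and has length $\sw$. On this fibre, $\cE_\tau(\cG)$ is the module
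\begin{equation}\label{eq:univ}
M\oplus\Der(\Phi,M),\qquad\gamma(v,\xi)=(\gamma v+\xi(\gamma),\xi).
\end{equation}
\item For a bounded complex $K$ of aligned local systems,
\begin{equation}\label{eq:push}
R\pi_*K\cong\Tot\bigl[\iota_\tau^*K\longrightarrow\cN_\tau(K)\bigr],
\end{equation}
where the arrow sends $v$ to the cocycle $\gamma\mapsto v-\gamma v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\cG_!=\ker(\cG\to\iota_{\tau*}\iota_\tau^*\cG)$. The triangle $R\pi_*\cG_!\to R\pi_*\cG\to\iota_\tau^*\cG$ shows that $R\pi_*\cG_!$ has locally constant cohomology sheaves and commutes with base change. On a fibre it is concentrated in degree $1$, where it classifies $\cG$-torsors trivialized at $\tau$. These form the module $\Der(\Phi,M)$, which has length $\sw$ by \eqref{eq:gos}. Set $\cN=\cN_\tau(\cG)=R^1\pi_*\cG_!$.

For any sheaf $\cN'$ on $W$, adjunction gives
\[
\Hom(\pi^*\cN',\cG_!)=0,\qquad\operatorname{Ext}^1(\pi^*\cN',\cG_!)=\Hom(\cN',\cN).
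\]
So the identity of $\cN$ defines an extension $0\to\cG_!\to\mathcal U\to\pi^*\cN\to0$, which is unique up to unique isomorphism and functorial in $\cG$. Since $R\pi_*\pi^*\cN=\cN$, we have $R\pi_*\mathcal U=0$.

Let $\cE=\cE_\tau(\cG)$ be the pushout of $\mathcal U$ along $\cG_!\to\cG$. It is an extension of local systems, hence a local system. It is split along $\iota_\tau$ because $\iota_\tau^*\cG_!=0$, and on a fibre it is the tautological extension \eqref{eq:univ}. Since $\cE/\mathcal U=\iota_{\tau*}\iota_\tau^*\cG$, we get $R\pi_*\cE=\iota_\tau^*\cG$. Thus $[\cE\to\pi^*\cN]$ is a functorial resolution of $\cG$ by $\pi_*$-acyclic sheaves, which gives \eqref{eq:push}. The formula for the arrow comes from taking invariants in \eqref{eq:univ}.
\end{proof}

\subsection{The elimination theorem}
\begin{definition}
Let $R,A$ be positive integers. A local system $\cG$ on $\bbA^m_k$ is \emph{$(R,A)$-bounded} if
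\[
|\chi(\bbA^j,\phi^*\cG)|\le RA^j
\]
for all $j\ge0$ and all maps $\phi:\bbA^j\to\bbA^m$ over $\bar k$ given by polynomials of degree at most $3$. A bounded complex is $(R,A)$-bounded if the direct sum of its terms is.
\end{definition}

Such a local system has rank at most $R$. On any curve $\bbA^1\to\bbA^m$ of degree at most $3$, its Swan conductor is at most $R(A+1)$.

\begin{notation}
We write the points of $\bbA^m=\bbA^{m-1}\times\bbA^1$ as $(c,t)$. For $\alpha,\beta\in\bbA^{m-1}$, let $\sigma_{\alpha,\beta}$ be the automorphism $(c,t)\mapsto(c+\alpha t^2+\beta t,t)$.
\end{notation}

\begin{theorem}\label{thm:elim}
Let $K$ be an $(R,A)$-bounded complex of local systems on $\bbA^m_k$, with $m\ge1$. Let $\cG=\bigoplus K^i$ and $B\ge R(A+2)^2$. There is a nonzero $\Delta\in k[\alpha,\beta]$ of degree at most $B$ with the following property. Let $\alpha,\beta,\tau$ be defined over a finite extension of $k$, with $\Delta(\alpha,\beta)\ne0$, and put $\sigma=\sigma_{\alpha,\beta}$. Then:
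\begin{enumerate}
\item the terms of $\sigma^*K$ are aligned;
\item the complex $K^+=\Tot[\iota_\tau^*\sigma^*K\to\cN_\tau(\sigma^*K)]$ represents $R\pi_*\sigma^*K$, and is $(R(A+2),A)$-bounded;
\item both $\cE=\cE_\tau(\sigma^*\cG)$ and $\pi^*\iota_\tau^*\cE$ have rank at most $B$, and Swan conductor at most $B$ on every line.
\end{enumerate}
\end{theorem}

\begin{example}
The Artin--Schreier sheaf of $ct$ on $\bbA^2$ is not aligned, since its conductor drops at $c=0$. After the substitution it is the sheaf of $\alpha t^3+\beta t^2+ct$. One can take $\Delta=\alpha$ if $p\ne3$, and $\Delta=\beta$ if $p=3$.
\end{example}

We first recall Achinger's theorem \cite{Ach}, with a short proof in the form we need.

\begin{lemma}\label{lem:bertini}
For $(\alpha,\beta)$ in a dense open set, $\sigma_{\alpha,\beta}^*\cG$ is aligned.
\end{lemma}

\begin{proof}
Work over $\bar k$. Pull $\cG$ back to $\{u\ne0\}\subset\bbA^{m-1}\times\bbA^1$ by $(v,u)\mapsto(v/u^2,1/u)$, and extend by zero. By Beilinson's theorem \cite[Theorem 1.3]{Bei}, the singular support $SS$ of this sheaf is a closed conical subset of the cotangent bundle of dimension at most $m$. So for general $\alpha$, its fibre over $(\alpha,0)$ is contained in finitely many lines. For general $(\alpha,\beta)$, no nonzero covector in this fibre annihilates the vector $(\beta,1)$.

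Near $t=\infty$, the map $\sigma_{\alpha,\beta}$ becomes $h(c,u)=(\alpha+\beta u+cu^2,u)$. Along $u=0$ we have $h^*\omega=\langle\omega,(\beta,1)\rangle\,du$ for every covector $\omega$. For nonzero $\omega\in SS$, this does not lie in the span of the $dc_i$. Hence the pair formed by $h$ and the projection $(c,u)\mapsto c$ is $SS$-transversal near $u=0$.

By the definition of singular support, $\bbA^{m-1}\times\bbP^1\to\bbA^{m-1}$ is locally acyclic near $t=\infty$ for the extension by zero of $\sigma_{\alpha,\beta}^*\cG$. It is locally acyclic elsewhere by smoothness. Since it is proper, the direct images are locally constant. So the Euler characteristic of the fibres is constant, and \eqref{eq:gos} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elim}]
Let $W$ be the space of triples $(\alpha,\beta,c)$. Apply Lemma~\ref{lem:swan} to the pullback of $\cG$ by
\[
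W\times\bbA^1\longrightarrow\bbA^m,\qquad(\alpha,\beta,c,t)\longmapsto\sigma_{\alpha,\beta}(c,t).
\]
This map has degree at most $3$. Let $\Delta\in k[\alpha,\beta,c]$ be a reduced equation of $\Sigma$, with $\Delta=1$ if $\Sigma$ is empty. If $\Delta$ involved $c$, then for general $(\alpha,\beta)$ it would vanish at some values of $c$ and not at others. This contradicts Lemma~\ref{lem:bertini}. So $\Delta\in k[\alpha,\beta]$, and (1) follows.

To bound $\deg\Delta$, we may assume that $\Sigma$ is not empty. A general line $\mathfrak l\subset W$ meets $\Sigma$ in $\deg\Delta$ points. The generic rank of $\cH|_{\mathfrak l}$ is at most $R(A+1)$. By \eqref{eq:tri} and Poincar\'e duality on $\mathfrak l$ and on $\mathfrak l\times\bbA^1$, we have $|\chi_c(\mathfrak l,\cH)|\le RA+RA^2$. Each point of $\mathfrak l\cap\Sigma$ contributes at least $1$ to the sum in \eqref{eq:gos}, and the other points contribute $0$. Therefore
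\[
\deg\Delta\le R(A+1)+RA+RA^2\le B.
\]

Lemma~\ref{lem:nori} shows that $K^+$ represents the direct image. The sum of its terms is $\cG^+=\iota_\tau^*\sigma^*\cG\oplus\cN_\tau(\sigma^*\cG)=\iota_\tau^*\cE$. Let $\phi:\bbA^j\to\bbA^{m-1}$ have degree at most $3$. The maps
\[
\phi_0(w)=\sigma(\phi(w),\tau),\qquad\phi_1(w,t)=(\phi(w)+\alpha t^2+\beta t,t)
\]
still have degree at most $3$. By \eqref{eq:push} and base change,
\[
\chi(\bbA^j,\phi^*\cG^+)=2\chi(\bbA^j,\phi_0^*\cG)-\chi(\bbA^{j+1},\phi_1^*\cG).
\]
This is at most $R(A+2)A^j$ in absolute value, which proves (2).

Both sheaves in (3) have the rank of $\cG^+$, which is at most $R(A+2)$. On a line, the conductor of $\sigma^*\cG$ is at most $R(A+1)$, and that of $\pi^*\cG^+$ is at most $R(A+2)(A+1)$. The conductor of $\cE$ is at most their sum, and $R(A+1)(A+3)\le B$.
\end{proof}

\section{Equations for covers of affine space}\label{sec:eq}

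\subsection{Generators of small degree}
Let $Z\to\bbA^m$ be finite \'etale of degree $e$ over a perfect field. If $h\in\cO(Z)$ has characteristic polynomial $T^e+a_1T^{e-1}+\dots+a_e$, put
\[
\deg h=\max_i\ (\deg a_i)/i.
\]
This is the largest pole order of $h$ above the hyperplane at infinity, normalized so that linear forms have order $1$. In particular, $\deg(h+h')\le\max(\deg h,\deg h')$, $\deg hh'\le\deg h+\deg h'$, and $\deg h^p=p\deg h$. The degree does not increase on restriction to an affine subspace. It is preserved on a general line through any given point.

We say that a cover $Z\to\bbA^m_k$ has \emph{slope at most $B$} if, on every line over $\bar k$, the upper ramification groups $I^u$ at infinity act trivially on the fibre of $Z$ for all $u>B$.

\begin{theorem}\label{thm:gen}
If $Z\to\bbA^m_k$ has slope at most $B\ge0$, then $\cO(Z)$ is generated as a $k[x_1,\dots,x_m]$-algebra by elements of degree at most $m(B+2)$.
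\end{theorem}

\begin{proof}
We first bound derivatives on a line with coordinate $t$. At a place above infinity, let $\varpi$ be a uniformizer, put $z=1/t$, and normalize the valuation by $v(z)=1$. Let $I$ be the inertia group of the local Galois closure. Since $dz/d\varpi$ generates the different, \cite[IV]{Ser} gives
\[
v(dz/d\varpi)\le\int_{-1}^\infty\bigl(1-|I^u|^{-1}\bigr)\,du\le B+1.
\]
We also have $v(dh/d\varpi)\ge v(h)-1$ and $t\,dh/dt=-z\,(dh/d\varpi)/(dz/d\varpi)$. So on the line, $t\,d/dt$ raises degrees by at most $B+1$.

For $b\in k^m$, the vector field $\vartheta_b=\sum_i(x_i-b_i)\partial_i$ acts on $\cO(Z)$. It restricts to $t\,d/dt$ on every line through $b$. Using a general such line, we get $\deg\vartheta_bh\le\deg h+B+1$. Each $\partial_i$ is a difference of two such vector fields, so
\begin{equation}\label{eq:der}
\deg\partial_ih\le\deg h+B+1.
\end{equation}

Since $Z$ is \'etale over $\bbA^m$, every $h$ is uniquely a sum $\sum_\epsilon x^\epsilon h_\epsilon^p$, with $h_\epsilon\in\cO(Z)$ and $\epsilon\in\{0,\dots,p-1\}^m$. The components are given by
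\[
h_\epsilon^p=(-1)^m(\partial_1\cdots\partial_m)^{p-1}\Bigl(h\prod_ix_i^{p-1-\epsilon_i}\Bigr).
\]
By \eqref{eq:der}, $p\deg h_\epsilon\le\deg h+m(p-1)(B+2)$. Hence $\deg h_\epsilon<\deg h$ whenever $\deg h>m(B+2)$. The degrees of nonzero elements lie in $\frac1{e!}\bbZ_{\ge0}$, so the theorem follows by induction.
\end{proof}

\subsection{Recovering a cover from one fibre}
To compare a special fibre with the generic one, we need equations that involve no choices.

\begin{definition}\label{def:sig}
Fix an integer $a\ge1$ and a power $Q$ of $p$. Let $C\to\bbA^1_\kappa$ be a geometrically connected finite \'etale cover over a perfect field $\kappa$, with a rational point above $t=0$. Expansion at this point embeds the finite-dimensional space
\[
V_a=\{h\in\cO(C):\deg h\le a\}
\]
in $\kappa[[t]]$. Let $(\theta_i)$ be its reduced echelon basis. Thus $\theta_i=t^{o_i}+\cdots$, with $o_1<o_2<\cdots$, and $t^{o_j}$ does not occur in $\theta_i$ for $j\ne i$. The \emph{signature} of the pointed cover is the list of characteristic polynomials of the $\theta_i^Q$, which lie in $\kappa[t,T]$.
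\end{definition}

The signature is unchanged by extension of the perfect field $\kappa$. So it depends only on the geometric isomorphism class of the pointed cover. For a geometrically Galois cover, it does not depend on the point.

\begin{definition}
A point of $\bbA^r(\bar k)$ is \emph{$D$-generic over $k$} if no nonzero polynomial over $k$ of degree at most $D$ vanishes at it.
\end{definition}

If $\zeta$ has degree at least $(D+1)^r$ over $k$, the point with coordinates $\zeta^{(D+1)^i}$, $0\le i<r$, is $D$-generic.

\begin{proposition}\label{prop:spec}
There is an absolute constant $C_0$ with the following property. Let $Z\to\bbA^{m-1}\times\bbA^1$ be a connected finite \'etale cover over $k$, of degree $e$ and slope at most $B$, with a section over $t=0$. Assume $|k|\ge e^2$, $a\ge m(B+2)$ and $Q>4e^3a$. Put $D=Q^{C_0}$.
\begin{enumerate}
\item The generic fibre of $Z\to\bbA^{m-1}$ is geometrically connected. The coefficients of its signature are quotients of polynomials in $k[c]$ of degree at most $D$. The splitting field of this signature over $k(c,t)$ is the Galois closure of $k(Z)$.
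\item If $c^*$ is $D$-generic over $k$, then $Z_{c^*}$ is geometrically connected, and its signature is obtained from the generic one by setting $c=c^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
The generic fibre is connected and has a rational point, so it is geometrically connected. By Theorem~\ref{thm:gen} and the assumption on $|k|$, some $y\in\cO(Z)$ of degree at most $a$ separates the $e$ geometric points above the origin. Let $\mu(c,t,T)$ be its characteristic polynomial, and let $\delta(c,t)$ be the discriminant of $\mu$. Then $\delta(c,0)\ne0$. Put $S=2e^2a$, so that $\deg\delta\le S$ and $Q>2eS$.

\emph{Step 1: a criterion for membership in $V_b$.} Consider the fibre over a closed or generic point $c$ at which $\delta(c,0)\ne0$. Work over the perfect closure $\kappa$ of the residue field. For an integer $b\ge0$, define $V_b$ as above; this makes sense for a disconnected fibre too. Let $U(J)$ be the $\kappa$-span of the $t^jy^i$ with $0\le i<e$ and $0\le j\le J$. Cramer's rule for the trace form, whose determinant is $\delta$, gives
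\begin{equation}\label{eq:cramer}
\delta V_b\subset U(b+S).
\end{equation}
We claim that, for a rational function $h$ on the fibre,
\begin{equation}\label{eq:crit}
h\in V_b\iff\delta h^Q\in U(bQ+S).
\end{equation}
The forward implication is \eqref{eq:cramer} applied to $h^Q$. Conversely, assume the right side. At a finite place, which is unramified, $h$ has a pole of order at most $S/Q<1$, hence no pole. At an infinite place, its normalized pole order is at most $b+2S/Q<b+1/e$. This order has denominator at most $e$, so it is at most $b$.

\emph{Step 2: a linear system.} Let $b\in\{0,a\}$. Since $\kappa$ is perfect, \eqref{eq:cramer} and \eqref{eq:crit} identify $\{h^Q:h\in V_b\}$ with the set of solutions $(u,w)$ over $\kappa$ of
\begin{equation}\label{eq:system}
\delta^{-Q}\sum_{i<e,\ j\le b+S}u_{ij}(t^jy^i)^Q=\delta^{-1}\sum_{i<e,\ j\le bQ+S}w_{ij}t^jy^i,
\end{equation}
the common value being $h^Q$. Clear denominators and reduce modulo $\mu$. The result is a linear system of size $Q^{O(1)}$. Its entries are polynomials in $k[c]$ of degree $Q^{O(1)}$, and they are the same polynomials for all the fibres considered.

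The Taylor coefficients of $y$ along the section are determined recursively by $\mu=0$. The only divisions are by $\partial_T\mu(c,0,y(c,0))$, which divides $\delta(c,0)$. So the Taylor coefficients of $h^Q$ up to order $eaQ$ are linear forms in $w$, whose coefficients lie in $k[c,1/\delta(c,0)]$ and have numerators and denominators of degree $Q^{O(1)}$.

\emph{Step 3: specialization.} Consider the dimension of $V_0$, and the dimensions of the subspaces of $V_a$ vanishing to order at least $o$ at the marked point, for $0\le o\le ea+1$. By Step~2, each is the corank of a matrix of size $Q^{O(1)}$ with entries in $k[c]$ of degree $Q^{O(1)}$. For large $C_0$, all minors of these matrices have degree at most $D$, and so does $\delta(c,0)$. The dimensions therefore take their generic values at $c^*$.

In particular, $\dim V_0=1$ at $c^*$, so $Z_{c^*}$ is geometrically connected. A nonzero element of $V_a$ then vanishes to order at most $ea$. Hence the orders $o_i$ at $c^*$ are the generic ones.

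On both fibres, $\theta_i^Q$ is the unique solution of \eqref{eq:system} in which $t^{Qo_j}$ has coefficient $1$ for $j=i$, and $0$ for $j\ne i$. By Cramer's rule, the generic solution has coordinates in $k(c)$ of degree $Q^{O(1)}$, and it specializes to the solution at $c^*$. The same then holds for its characteristic polynomial, after enlarging $C_0$.

Finally, the generic $\theta_i^Q$ lie in $k(Z)$, and their $k(c)$-span contains $y^Q$. The element $y^Q$ generates the separable extension $k(Z)/k(c,t)$. This proves the assertion about the splitting field.
\end{proof}

\section{Computing \'etale cohomology}\label{sec:alg}
Time is measured in bit operations. A Las Vegas algorithm uses random bits and never returns a wrong answer.

\begin{theorem}\label{thm:main}
There is a Las Vegas algorithm with the following specification. The input consists of $\bbF_q$, $\ell$, $\nu$, and polynomials $f_1,\dots,f_s\in\bbF_q[x_1,\dots,x_n]$ of degree at most $d$, where $d\ge2$, defining
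\[
X=V(f_1,\dots,f_r)\setminus V(f_{r+1},\dots,f_s).
\]
The output is, for every $i$, a finite $\Lambda$-module with an automorphism, isomorphic to $\HH^i_c(X_{\overline\bbF_q},\Lambda)$ with its Frobenius. The expected time is
\[
\ell^{\,(\nu p)^{O(1)}d^{O(n)}}(s\log q)^{O(1)}.
\]
For multi-homogeneous polynomials of total degree at most $d$ on $\bbP^{n_1}\times\dots\times\bbP^{n_h}$, with $n=\sum n_i$, the same holds with $d^{O(n^2)}$ in place of $d^{O(n)}$.
\end{theorem}

\subsection{Subroutines}
We use the following known algorithms over a finite field $\kappa$.
\begin{enumerate}
\item[(S1)] Suppose that $D$ bounds the number and the degrees of some polynomials in $\kappa[x_1,\dots,x_m][T]$, and the degree of their splitting field, assumed separable. One can compute this field, its Galois group, the fixed field of a given subgroup, and factorizations over such fields, in expected time polynomial in $p$, $D^{m+1}$ and $\log|\kappa|$. This combines multivariate factorization \cite{Len} with the standard method of norms and primitive elements (cf.\ \cite{Lan}).
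\item[(S2)] On a curve given by a plane equation, one can compute places, local expansions, divisors of functions and Riemann--Roch spaces in expected polynomial time \cite{Hes}, \cite[\S2]{Die}.
\item[(S3)] The zeta function of a plane curve of degree $D$ can be computed in time polynomial in $p$, $D$ and $\log|\kappa|$ \cite{LW}. With (S2), this gives the zeta function of the smooth model.
\item[(S4)] Suppose we are given a geometrically integral plane curve of degree $D$, its smooth model, a rational point, and its zeta function. Let $J$ be its Jacobian. A probabilistic algorithm, correct with probability at least $1/2$, decomposes $J(\kappa)[\ell^\nu]$ into cyclic groups with explicit generators. Its time is polynomial in $D$, $\log|\kappa|$ and $\ell^\nu$. The coordinates of a given class in these generators can also be found in polynomial time \cite[Theorem 1]{Cou}.
\end{enumerate}

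\begin{definition}
A \emph{presentation} of a bounded complex $K$ of local systems on $\bbA^m_k$ consists of:
\begin{enumerate}
\item a Galois extension $L=k(x)(\eta)$ that is the function field of a finite \'etale cover of $\bbA^m_k$, with $\eta$ integral over $k[x]$;
\item the minimal polynomial of $\eta$, and the action of $G=\Gal(L/k(x))$ on $\eta$;
\item matrices describing the generic fibre of $K$ as a complex of $\Lambda[G]$-modules.
\end{enumerate}
\end{definition}

A presentation determines $K$, since $\bbA^m$ is normal. The field $L$ may contain new constants.

\begin{notation}
Fix an integer $B\ge\max(p,\nu,m)$. A quantity is \emph{moderate} if it is at most $\ell^{B^{O(1)}}$. A computation over $k$ is \emph{feasible} if a Las Vegas algorithm performs it in expected time $\ell^{B^{O(1)}}(\log|k|)^{O(1)}$. A $\Lambda$-module of length at most $B$ has at most $\ell^{B^2}$ automorphisms, and their number divides the moderate integer
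\[
\Omega=\ell^{B^2}\prod_{i=1}^B(\ell^i-1).
\]
\end{notation}

\subsection{Computing one fibre}
\begin{proposition}\label{prop:fibre}
Let $\cG$ be a presented local system on $\bbA^1_\kappa$, with $\kappa$ finite. Suppose that $|G|$ and $\deg\eta$ are moderate, and that $\operatorname{rank}\cG+\Sw_\infty\cG\le B$. Let $C$ be the Galois cover of $\bbA^1_{\bar\kappa}$ defined by the representation \eqref{eq:univ}, with $\tau=0$. It is feasible to compute an equation of $C$ of moderate degree, over an extension of $\kappa$ of moderate degree.
\end{proposition}

\begin{proof}
Let $\Phi$ and $M$ be as in Lemma~\ref{lem:nori}. We identify curves with their smooth complete models, and write $CY$ for a compositum.

\emph{Step 1: removing ramification.} Let $j$ be least with $\ell^j\ge\ell^\nu|G|$. Replace $\kappa$ by its extension of degree $|G|\,\Omega\,\ell^j$. Now $\kappa$ contains $\mu_{\ell^j}$. The Frobenius at $t=0$ acts trivially on $\cE_0(\cG)$ and on the cover defined by $L$. Let $Y$ be a component of that cover, and obtain $Y_1$ from $Y$ by adjoining $(1-t)^{1/\ell^j}$. The covers $C$, $Y$ and $Y_1$ are Galois over $\kappa(t)$ and split completely at $t=0$. So they and their composita are geometrically connected. Let $\Gamma_1$ be the Galois group of $Y_1$, and let $J$ be its Jacobian.

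By \eqref{eq:univ}, the group of $CY/Y$ embeds in $\Hom(\Der(\Phi,M),M)$. So it is abelian and killed by $\ell^\nu$. This cover is ramified only above infinity, where it is tame with index dividing $\ell^\nu$. The ramification indices of $Y_1/Y$ above infinity are divisible by $\ell^\nu$. By Abhyankar's lemma, $CY_1/Y_1$ is \'etale everywhere.

\emph{Step 2: locating the cover in the Jacobian.} Fix an isomorphism $\Lambda\cong\mu_{\ell^\nu}$. Kummer theory identifies the characters of $\Gal(CY_1/Y_1)$ with a subgroup of $J(\kappa)[\ell^\nu]$. This subgroup is generated by the restrictions of the functions $\lambda\circ\xi$, with $\lambda\in M^\vee$ and $\xi\in\Der(\Phi,M)$. For fixed $\xi$, the cocycle identity shows that $\lambda\mapsto\lambda\circ\xi$ is $\Gamma_1$-equivariant. The subgroup is therefore contained in
\[
\Xi=\sum_\varphi\varphi(M^\vee),\qquad\varphi\in\Hom_{\Gamma_1}\bigl(M^\vee,J(\kappa)[\ell^\nu]\bigr).
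\]
The curve $Y_1$ has a plane model of moderate degree. By (S1)--(S4), we compute $J(\kappa)[\ell^\nu]$ and the matrices by which $\Gamma_1$ acts on it. We then find $\Xi$ by linear algebra over $\Lambda$.

\emph{Step 3: the group $\Xi$ has moderate order.} Let $Y_1^\circ$ be the part of $Y_1$ above $\bbA^1\setminus\{1\}$. The module of maps $\varphi$ embeds in $\HH^1(Y_1^\circ,M)^{\Gamma_1}$. By the Hochschild--Serre sequence, its length is at most
\[
\len\HH^1(\bbA^1\setminus\{1\},\cG)+\len\HH^2(\Gamma_1,M).
\]
The first term is at most $\operatorname{rank}\cG+\Sw_\infty\cG\le B$.

For the second term, let $P$ be a Sylow $\ell$-subgroup of $\Gamma_1$, of order $\ell^b$. Here $b\le B^{O(1)}$. The Hochschild--Serre sequences of a central series of $P$ give $\dim\HH^2(P,\bbF_\ell)\le\binom{b+1}2$. Restriction to $P$ is injective, and $M$ is an iterated extension of at most $B$ trivial $P$-modules $\bbF_\ell$. So the second term is at most $B\binom{b+1}2$. Hence $\Xi$ has length $B^{O(1)}$.

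\emph{Step 4: extracting and certifying $C$.} For $B^{O(1)}$ generators $[\mathfrak d_i]$ of $\Xi$, compute functions $h_i$ with divisor $\ell^\nu\mathfrak d_i$. Let $\kappa'/\kappa$ have degree $\ell^\nu$, so that every element of $\kappa$ is an $\ell^\nu$-th power in $\kappa'$. Adjoin the $\ell^\nu$-th roots of the $h_i$ to $\kappa'(Y_1)$. The resulting field has constant field $\kappa'$, contains $\kappa'(C)$, and is unramified outside $t=1,\infty$. It is Galois over $\kappa'(t)$ because $\Xi$ is $\Gamma_1$-stable. Its degree is moderate by Step~3.

Compute its Galois group, and then the $M$-valued cocycles on this group that vanish on the inertia groups above $t=1$. These form a submodule of $\Der(\Phi,M)$. They form the whole module, because every cocycle factors through the group of $C$. The fixed field of the kernel of \eqref{eq:univ} is $\kappa'(C)$.

An error in (S4) can be detected. We check the Galois and ramification properties just stated, and the constant field. We also check that the module of cocycles found has length $\Sw_\infty\cG$; this number is computed from the ramification groups of $Y$ by (S2). By Lemma~\ref{lem:nori}, these checks certify the answer. If a check fails or the time bound is exceeded, we start again.
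\end{proof}

\subsection{Computing one direct image}
\begin{proposition}\label{prop:step}
Let $K$ be a presented $(R,A)$-bounded complex on $\bbA^m_k$, with $m\ge1$ and $R(A+2)^2\le B$. Suppose that $|G|$ and $\deg\eta$ are moderate. It is feasible to compute an extension $k'/k$ of moderate prime degree greater than $\ell^B$, and a presented $(R(A+2),A)$-bounded complex $K^+$ on $\bbA^{m-1}_{k'}$, such that
\[
\HH^i(\bbA^{m-1},K^+)\cong\HH^i(\bbA^m,K)
\]
as $\Gal(\bar k/k')$-modules for all $i$. The new presentation satisfies
\begin{equation}\label{eq:growth}
|G^+|\le\ell^{2B^2}|G|,\qquad\deg\eta^+\le\max(2\deg\eta,D_1),
\end{equation}
where $D_1$ is moderate and depends only on $p$, $\ell$ and $B$.
\end{proposition}

\begin{proof}
\emph{Step 1: coordinates.} Choose $k'/k$ of moderate prime degree greater than $\ell^B$, $|G|$ and $(B+1)^{2m}$. Several choices below require $|k'|$ to exceed a moderate number, and we take the degree large enough for them. Choose $(\alpha,\beta)$ with coordinates in $k'$ that is $B$-generic over $k$. Then $\Delta(\alpha,\beta)\ne0$, so Theorem~\ref{thm:elim} applies for every $\tau$. We never compute $\Delta$.

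Replace $K$ and its presentation by their pullbacks under $\sigma_{\alpha,\beta}$, over $k'$. This at most doubles $\deg\eta$. Put $\cG=\bigoplus K^i$ and $\cE=\cE_0(\cG)$.

\emph{Step 2: the cover to be found.} The scheme $\operatorname{Isom}(\pi^*\iota_0^*\cE,\cE)$ is finite \'etale over $\bbA^m_{k'}$, and the identity defines a section over $t=0$. Let $Z$ be the component containing this section. Its degree is at most $\ell^{B^2}$, and its Galois closure has degree at most $\ell^{2B^2}$. Every ramification break of a local system is at most its Swan conductor. So $Z$ has slope at most $B$, by Theorem~\ref{thm:elim}(3).

On each geometric fibre, the component of $Z$ through the marked point is the cover $C$ of Proposition~\ref{prop:fibre}. Indeed, the orbit of the identity under the fundamental group of the fibre is the monodromy group of \eqref{eq:univ}.

\emph{Step 3: its equations.} Put $a=B(B+2)$, let $Q$ be the least power of $p$ above $4\ell^{3B^2}a$, and put $D=Q^{C_0}$. Choose a point $c^*$ of moderate degree that is $D'$-generic over $k'$. Here $D'$ is the larger of $2D$ and the degree of the discriminant of $\eta$.

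Specializing the presentation at $c^*$ and taking a component gives a presentation of $\cG$ on the fibre. There, rank plus conductor equals the rank of $\cE$, which is at most $B$. By Proposition~\ref{prop:spec}, $Z_{c^*}$ is geometrically connected. So Proposition~\ref{prop:fibre} computes it, and (S2) gives its signature.

Each coefficient of this signature is a value $\zeta=u(c^*)/w(c^*)$, where $u/w$ is the generic coefficient and $u,w\in k'[c]$ have degree at most $D$. By linear algebra over $k'$, find polynomials $u_1$ and $w_1\ne0$ of degree at most $D$ with $u_1(c^*)=\zeta w_1(c^*)$. Then $u_1w-uw_1$ has degree at most $2D$ and vanishes at $c^*$, so it is zero. We have thus recovered the generic signature.

Let $E$ be the compositum of $L$ and the splitting field of this signature. By Proposition~\ref{prop:spec}, $E$ is the function field of a Galois \'etale cover of $\bbA^m_{k'}$ that dominates $Z$. Its degree is at most $\ell^{2B^2}|G|$.

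Multiplying the roots of the signature by a common denominator makes them integral, of degree at most a moderate number $D_1$ depending only on $p,\ell,B$. A $k'$-linear combination $\varepsilon$ of these elements and $\eta$ generates $E$. We compute it, its minimal polynomial $F(c,t,T)$, and the Galois group by (S1).

\emph{Step 4: the direct image.} Choose $\tau\in k'$ such that $F(c,\tau,T)$ is separable. Let $\eta^+$ be a root of this polynomial. It determines a place of $E$ above $t=\tau$, with residue field $L^+=k'(c)(\eta^+)$. This is the function field of a Galois \'etale cover of $\bbA^{m-1}_{k'}$. Its group $G^+$ is the decomposition group of the place.

Let $\Gamma\subset\Gal(E/k'(c,t))$ be the image of the fundamental group $\Phi$ of the geometric generic fibre, based at $\tau$. Both $G^+$ and $\Gamma$ are found by factoring. The group $G^+$ corresponds to the roots of the irreducible factor of $F(c,\tau,T)$ that vanishes at $\eta^+$. The group $\Gamma$ corresponds to the roots of the irreducible factor of $F$ over $L^+(t)$ that passes through $(\tau,\eta^+)$. This factor is absolutely irreducible, since it has a smooth rational point.

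Because $E$ contains $k'(Z)$, every $\cG$-torsor on the geometric generic fibre is split by $E$. Hence $\Der(\Phi,K^i)=\Der(\Gamma,K^i)$ for each $i$. By Lemma~\ref{lem:nori}, the generic fibre of $K^+$ is
\[
\Tot\bigl[K\longrightarrow\Der(\Gamma,K)\bigr].
\]
An element $g\in G^+$ acts on $K$ through $G$, and on cocycles by $(g\xi)(\gamma)=g\,\xi(g^{-1}\gamma g)$. This complex is computed by linear algebra of moderate size. Since $\deg\eta^+\le\deg\varepsilon$, the bounds \eqref{eq:growth} hold. The remaining assertions follow from Theorem~\ref{thm:elim}(2).
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the fact that, for a Zariski locally trivial $\bbA^b$-bundle $X'\to X$,
\begin{equation}\label{eq:bundle}
\HH^i_c(X,\Lambda)\cong\HH^{i+2b}_c(X',\Lambda)(b).
\end{equation}

\emph{Step 1: reduction to affine space.} The square matrices of size $n_i+1$ with rank one and trace one form an affine variety, defined in degree $2$. Taking the image makes it an $\bbA^{n_i}$-bundle over $\bbP^{n_i}$; this is Jouanolou's device. The product of these bundles lies in an affine space of dimension $O(n^2)$. The preimage of $V(f_j)$ is defined by at most $2^n$ polynomials, obtained by evaluating $f_j$ at one column of each matrix. By \eqref{eq:bundle}, it suffices to treat $X\subset\bbA^n$. Put
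\[
N=3n+3,\qquad A=3d+7,\qquad B=\nu p(A+2)^{N+1}.
\]

\emph{Step 2: reduction to few equations.} Pass to an extension $k$ of $\bbF_q$ of moderate prime degree greater than $\ell^B$. A closed subset of $\bbA^n$ is defined by $n+1$ general linear combinations of its equations. By B\'ezout's inequality, random combinations over $k$ fail with probability at most $(n+1)d^n/|k|\le1/2$. Success can be checked in time $(sd^{n^2}\log|k|)^{O(1)}$ by the effective Nullstellensatz \cite{Kol}.

We may therefore write $X=V(f_0,\dots,f_n)\setminus V(h_0,\dots,h_n)$. Introduce variables $w_0,\dots,w_n$, and put $f_{n+1}=\sum w_ih_i-1$. Then
\[
X'=V(f_0,\dots,f_{n+1})\subset\bbA^{2n+1}
\]
is an $\bbA^n$-bundle over $X$.

\emph{Step 3: reduction to a local system.} On $\bbA^N=\bbA^{2n+1}\times\bbA^{n+2}$, consider the polynomial $f=\sum_{i=0}^{n+1}\lambda_if_i$, of degree at most $d+2$. The direct image of $\Lambda$ under the Artin--Schreier cover $z^p-z=f$ is $\Lambda\oplus\cF$, where $\cF$ is self-dual with stalks $\Lambda^{p-1}$.

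Over a point outside $X'$, the function $f$ is a nonzero linear form in $\lambda$. The cover of that fibre is again an affine space, so $\cF$ has no compactly supported cohomology on it. Over $X'$ the function $f$ vanishes, and $\cF$ is constant. Proper base change and Poincar\'e duality give
\begin{equation}\label{eq:AS}
\HH^i_c(X',\Lambda)^{\oplus(p-1)}\cong\HH^{4n+2-i}(\bbA^N,\cF)^\vee(-2n-1).
\end{equation}

We claim that $\cF$ is $(\nu p,A)$-bounded. Let $\psi$ be a nontrivial character of $\bbF_p$, and let $h$ be a polynomial of degree at most $e$ over a finite field. The degree bound of Bombieri and Adolphson--Sperber \cite{Bom,AS} states that $|\chi_c(\mathbb G_m^i,\mathcal L_\psi(h))|\le e^i$. Summing over the coordinate tori gives $|\chi_c(\bbA^j,\mathcal L_\psi(h))|\le(e+1)^j$. If $\phi$ has degree at most $3$, then $f\circ\phi$ has degree at most $A-1$. Hence
\[
|\chi(\bbA^j,\phi^*\cF)|=\nu\,\Bigl|\sum_{\psi\ne1}\chi_c\bigl(\bbA^j,\mathcal L_\psi(f\circ\phi)\bigr)\Bigr|\le\nu pA^j,
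\]
as claimed.

\emph{Step 4: elimination.} The sheaf $\cF$ has a presentation with $|G|\le p$ and $\deg\eta\le d+2$. Apply Proposition~\ref{prop:step} $N$ times. After $j$ steps the complex is $(\nu p(A+2)^j,A)$-bounded, so the hypothesis on $B$ holds at every step. By \eqref{eq:growth}, throughout the computation
\[
|G|\le p\,\ell^{2NB^2},\qquad\deg\eta\le2^N\max(d+2,D_1).
\]
These bounds are moderate, with the same constants at every step. The total degree of the field extensions is a product of $N+1\le B$ moderate numbers, so it is moderate too.

We end with a complex of Galois modules of total length at most $B$, over a finite field $k_0$. Its cohomology is $\HH^*(\bbA^N,\cF)$. By \eqref{eq:AS} and \eqref{eq:bundle}, we obtain $\HH^i_c(X,\Lambda)^{\oplus(p-1)}$ with the Frobenius of $k_0$. By the Krull--Schmidt theorem, this determines $\HH^i_c(X,\Lambda)$ with that Frobenius. We find it by searching through the $\ell^{O(B^2)}$ candidate modules and isomorphisms.

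\emph{Step 5: descent of Frobenius.} The degree $[k_0:\bbF_q]$ is a product of primes greater than $\ell^B$, so it has an inverse $b$ modulo $\Omega$. On $\HH^i_c(X,\Lambda)$, the Frobenius of $\bbF_q$ is the $b$-th power of the Frobenius of $k_0$.

The total expected time is $\ell^{B^{O(1)}}(s\log q)^{O(1)}$, and $B=\nu p\,d^{O(n)}$.
\end{proof}

\section{Counting classes and joins}\label{sec:app}
Fix $p$ and $\ell$, and put $P_\ell(V)=\sum_i\dim\HH^i(V,\bbF_\ell)\,T^i$. Following \cite{BP}, a closed subset $V\subset\bbP^n$ is \emph{cohomologically $r$-connected} if restriction from $\bbP^n$ is bijective in degrees below $r$ and injective in degree $r$. Here we use coefficients in $\bbF_\ell$.

\begin{corollary}\label{cor:count}
Let $\bbP$ be a product of projective spaces of total dimension $n$. Let $V\subset\bbP$ be defined by multi-homogeneous polynomials, given by an arithmetic circuit of size $\rho$ over $\bbF_q$. In expected time $2^{2^{(n+\rho)^{O(1)}}}(\log q)^{O(1)}$ one can:
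\begin{enumerate}
\item compute $P_\ell(V)$ and $P_\ell(\bbP\setminus V)$;
\item decide for which $r$ the set $V$ is cohomologically $r$-connected, if $\bbP=\bbP^n$;
\item compute $P_\ell(\operatorname{pr}(V))$, if $\bbP=\bbP^{n_1}\times\bbP^{n_2}$ and $\operatorname{pr}$ is the second projection.
\end{enumerate}
\end{corollary}

\begin{proof}
The polynomials have degree at most $2^\rho$, and can be expanded in singly exponential time. Part (1) follows from Theorem~\ref{thm:main}, with Poincar\'e duality for the complement. The condition in (2) is equivalent to the vanishing of $\HH^i_c(\bbP^n\setminus V,\bbF_\ell)$ for all $i\le r$.

For (3), put $r=2n_2+1$. Let $\mathrm J\subset\bbP^{(r+1)(n_1+1)-1}\times\bbP^{n_2}$ be the $r$-fold iterated relative join of $V$. It is defined by $r+1$ copies of the equations of $V$. The relative connectivity theorem of Basu and Patel \cite{BP} holds with coefficients in $\bbF_\ell$. It says that restriction from $\bbP^{(r+1)(n_1+1)-1}\times\operatorname{pr}(V)$ to $\mathrm J$ is bijective in degrees below $r$. So
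\[
P_\ell(\operatorname{pr}(V))\equiv(1-T^2)P_\ell(\mathrm J)\pmod{T^r}.
\]
The left side has degree less than $r$, and (1) applies to $\mathrm J$.
\end{proof}

A function in the counting class $\#\mathbf P^c_{\overline\bbF_p}$ of \cite{BP} is obtained by applying an integer circuit of polynomial size to the Poincar\'e polynomial of a fibre, which is itself defined by a circuit of polynomial size. With $P_\ell$ as the Poincar\'e polynomial, part (1) shows that every such function can be evaluated from its circuits in doubly exponential expected time.

\begin{corollary}
The problem solved in Theorem~\ref{thm:main} is elementary recursive. It can be solved deterministically in time triply exponential in the length of the input.
\end{corollary}

\begin{proof}
The expected time is doubly exponential in that length. Run the algorithm, within twice this bound, on every string of random bits. Some run halts, and its answer is correct.
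\end{proof}

\begin{remark}
For $n,d\ge3$, a smooth complete intersection of $n-1$ hypersurfaces of degree $d$ in $\bbP^n$ is a curve of genus $g$ with $2g\ge d^{n-1}$. Every \'etale cover on which all of its first cohomology mod $\ell$ becomes trivial has degree at least $\ell^{2g}$. So any method that writes down such covers needs doubly exponential time, already for curves. This is not a lower bound for computing the Betti numbers alone. Whether they can be computed in singly exponential time in positive characteristic remains open.
\end{remark}

\end{document}
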